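\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\epsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\title{On generic blowup for the complex Ginzburg--Landau equation\\ with strong nonlinear dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent A conjecture going back to Hocking and Stewartson, and developed by Popp, Stiller, Kuznetsov and Kramer, predicts that strong nonlinear dispersion prevents blowup for generic solutions of the focusing complex Ginzburg--Landau equation. We disprove it in every dimension, for every power and every value of the linear dispersion. When the nonlinear dispersion is large, any profile whose modulus has a nondegenerate positive local \emph{minimum} blows up after multiplication by a large constant. This is stable under perturbation and does not depend on the data away from the minimum. Without linear damping, an open dense set of decaying data blows up. The main tool is a pseudolocality theorem, obtained from a rigorous form of the phase gradient mechanism that was expected to arrest the collapse. We also prove that blowup of ODE type, known to be stable in the subcritical range, occurs only for a meagre set of data in the whole supercritical range.
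\end{abstract}

\section{Introduction}

This paper concerns singularities of the complex Ginzburg--Landau equation
\begin{equation}\label{cgl}
\psi_t=(1+i\beta)\Delta\psi+(1+i\delta)|\psi|^{p-1}\psi-\gamma\psi,\qquad x\in\R^d, \tag{CGL}
\end{equation}
with $p>1$ and $\beta,\delta,\gamma\in\R$. The cubic equation describes the amplitude of waves near a backward Hopf bifurcation. It arose in the study of plane Poiseuille flow \cite{SS}, and its other applications are reviewed in \cite{AK}. The Cauchy problem is locally well posed in $L^\infty(\R^d)$ and in the space $C_0(\R^d)$ of continuous functions vanishing at infinity. A solution \emph{blows up} if its maximal time of existence $T$ is finite, in which case $\|\psi(t)\|_\infty\to\infty$ as $t\to T$.

Most of the known singularities imitate the spatially constant solution. Let $\kappa=(p-1)^{-1/(p-1)}$. Blowup is of \emph{type I} if $(T-t)^{1/(p-1)}\|\psi(t)\|_\infty$ is bounded, and of type II otherwise. We call $x_*$ an \emph{ODE point} if
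\begin{equation}\label{odepoint}
(T-t)^{\frac1{p-1}}\big|\psi(x_*+y\sqrt{T-t},t)\big|\to\kappa\quad\text{as }t\to T,\ \text{locally uniformly in }y .
\end{equation}
Blowup is of \emph{ODE type} if it is of type I and has an ODE point. Its behaviour depends on the sign of
\[
\flat_*=p-\delta^2-(p+1)\beta\delta .
\]
In the subcritical range $\flat_*>0$, stable blowup of ODE type was found formally in \cite{HS} and constructed by Zaag \cite{Z} and by Masmoudi and Zaag \cite{MZ}. Chen, Hou, Nguyen and Wang \cite{CHNW} proved its stability in all dimensions, for a class of large data whose modulus has a nondegenerate global maximum. The critical case $\flat_*=0$ is treated in \cite{NZ,DNZ1}. On the line $\beta=\delta$ there is an energy, and negative energy forces blowup \cite{CDW}. Self-similar singularities near the Schr\"odinger limit are studied in \cite{PS,BRW,DF}.

For fixed $\beta$ and large $|\delta|$ we have $\flat_*<0$, and the accepted picture is different. Hocking and Stewartson \cite{HS} suggested in 1972 that generic solutions do not blow up in a large region of parameters; see the account in \cite{AK}. Kaplan, Kuznetsov and Steinberg \cite{KKS} explained this by the \emph{phase gradient mechanism}. The local frequency is $\delta|\psi|^{p-1}$, so an uneven amplitude creates large phase gradients, and diffusion then destroys the growing pulse. Popp, Stiller, Kuznetsov and Kramer \cite{PSKK} supported this picture by asymptotic and numerical analysis. The resulting conjecture is formulated in \cite{DNZ2} as follows:
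\begin{center}
\emph{for $\beta=0$ and large $\delta$, generic initial data do not lead to blowup.}
\end{center}
Duong, Nouaili and Zaag \cite{DNZ2} constructed flat blowup solutions of ODE type for $d=1$, $\beta=0$ and all $\delta$. They expect these solutions to be unstable, which would be consistent with the conjecture.

We show that the flat solutions are indeed exceptional, and that the conjecture is nevertheless false.

\subsection{Main results}

Fix $d\ge1$, $p>1$ and $\beta\in\R$. Let $\delta_0=\delta_0(d,p,\beta)$ be the constant of Theorem \ref{thm:pl} below, enlarged so that $\flat_*<0$ whenever $|\delta|\ge\delta_0$. By a \emph{solution on} $\Omega\times[0,t_1]$ we mean a function that is continuous on $\overline\Omega\times[0,t_1]$ and solves \eqref{cgl} classically in $\Omega\times(0,t_1]$. No boundary condition is imposed.

\begin{theorem}[Generic blowup]\label{thm:gen}
Let $|\delta|\ge\delta_0$ and $\gamma\le0$. There is an open dense subset of $C_0(\R^d)$ all of whose elements give solutions of \eqref{cgl} that blow up.
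\end{theorem}

For $\gamma>0$ small solutions decay, so the sign condition is necessary. The next result holds for every $\gamma$ and gives an explicit local criterion.

\begin{theorem}[Stable blowup from a local minimum]\label{thm:min}
Let $|\delta|\ge\delta_0$ and $\gamma\in\R$. Let $\phi\in C^2(B_r(x_0);\mathbb C)$ satisfy
\begin{equation}\label{locmin}
\phi(x_0)\ne0,\qquad \nabla|\phi|(x_0)=0,\qquad \nabla^2|\phi|(x_0)\ \text{is positive definite}.
\end{equation}
There exist $\Lambda_0,\eps_0>0$ with the following property. If $\Lambda\ge\Lambda_0$ and
\[
|\psi_0-\Lambda\phi|\le\eps_0\Lambda^{2-p}\quad\text{in }B_r(x_0),
\]
then \eqref{cgl} has no solution on $B_r(x_0)\times[0,2T_\Lambda]$ with initial data $\psi_0$, where $T_\Lambda=\frac1{p-1}|\Lambda\phi(x_0)|^{1-p}$. In particular, on $\R^d$, on a torus, or on a domain with any boundary condition, the solution blows up by time $2T_\Lambda$, whatever $\psi_0$ is outside $B_r(x_0)$.
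\end{theorem}

Our third result needs no largeness of $\delta$. It shows that the stability theorems of \cite{MZ,CHNW} have no analogue at any supercritical parameter.

\begin{theorem}[Instability of ODE type blowup]\label{thm:meagre}
Let $\flat_*<0$ and $\gamma\in\R$. The initial data that lead to blowup of ODE type form a meagre subset of $C_0(\R^d)$. The same holds in $L^\infty(\R^d)$.
\end{theorem}

Thus for $|\delta|\ge\delta_0$ and $\gamma\le0$, a Baire generic solution in $C_0(\R^d)$ blows up, and its blowup is not of ODE type.

\begin{remark}[Generic large data]
Condition \eqref{locmin} is open in $C^2$ and puts no restriction on the phase. On the circle, the nowhere vanishing functions whose modulus is a Morse function form an open dense subset of $C^2$, and each of them satisfies \eqref{locmin} at some point. So in the one-dimensional periodic problem, for every $\gamma$, all large multiples of a generic profile blow up.
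\end{remark}

\begin{remark}[Scope]
The threshold $\delta_0$ comes from a compactness argument and is not computed. Supercritical parameters with $|\delta|<\delta_0$ are covered only by Theorem \ref{thm:meagre}. We prove that a singularity forms, but we do not determine the place or the rate of the first one; see Remark \ref{rem:II}. Finally, the data in Theorem \ref{thm:min} are very flat on the length scale $|\psi_0|^{-(p-1)/2}$, so there is no conflict with the bounded solutions computed in \cite{PSKK}.
\end{remark}

\subsection{A pseudolocality theorem}

Theorems \ref{thm:gen} and \ref{thm:min} rest on an interior bound that assumes nothing about the size of the solution on the lateral boundary. Put $a=\frac2{p-1}$.

\begin{theorem}[Pseudolocality]\label{thm:pl}
There is $\delta_0=\delta_0(d,p,\beta)$ such that for each $|\delta|\ge\delta_0$ there is $\eta_0>0$ with the following property. Let $\psi$ be a solution on $B_r\times[0,t_1]$, where $t_1\le\eta_0r^2$ and $|\gamma|r^2\le1$. Then
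\[
|\psi(\cdot,0)|\le\eta_0r^{-a}\ \text{ in }B_r\qquad\Longrightarrow\qquad|\psi|\le(32/r)^{a}\ \text{ in }B_{r/4}\times[0,t_1].
\]
\end{theorem}

The name is taken from Perelman's theorem on Ricci flow \cite{P}. No such bound holds for the linear heat equation. Bounds of this kind are classical when the nonlinearity absorbs, but in \eqref{cgl} it amplifies. The estimate comes from the phase rotation.

\subsection{Ideas of the blowup analysis}

\paragraph{The mechanism.} Suppose that in similarity variables $(y,s)$ the modulus of the solution is close to $\kappa(1+y^TQy)$, with $Q$ a small symmetric matrix. To leading order,
\begin{equation}\label{law}
Q_s=4\flat_*Q^2 .
\end{equation}
This law underlies the formal expansions of \cite{HS,PSKK}, and a matrix version of it is central in \cite{CHNW}. If $\flat_*>0$, a maximum ($Q<0$) flattens and the solution converges to the ODE solution. If $\flat_*<0$, a maximum sharpens and the solution leaves the ODE regime. But now a \emph{minimum} flattens, because the phase gradients damp its higher flanks. The centre of a shallow dip therefore keeps following the ODE.

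\paragraph{Difficulties.} A dip is surrounded by a region where the amplitude is larger and the solution is far from the ODE regime. We have no profile there, no Lyapunov functional, and for $\beta\ne0$ no maximum principle. A burst of enormous amplitude in that region could in principle destroy the dip. So the perturbation cannot be controlled in a global norm, as it is in \cite{MZ,CHNW}.

\paragraph{Ideas and strategy.}\mbox{}

\smallskip\noindent\textit{Step 1 (Discrete rescaling).} In the spirit of the renormalization method of \cite{BK}, we advance the solution by a fixed similarity time and then rescale. In an exponentially weighted supremum norm this map is linear up to a quadratic error, and it yields \eqref{law}.

\smallskip\noindent\textit{Step 2 (Pseudolocality).} While a scale invariant Morrey norm is small, a local energy inequality holds uniformly in $\delta$. A two-point identity then shows that $|\psi|$ becomes independent of $x$ as $|\delta|\to\infty$. This is incompatible with the Morrey norm reaching its threshold. An $\eps$-regularity argument converts the Morrey bound into Theorem \ref{thm:pl}.

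\smallskip\noindent\textit{Step 3 (Stability of the dip).} We control the solution only on a ball of radius about $\log s$. Pseudolocality keeps it bounded on half of this ball during one step, and the rescaling more than restores the lost radius. A similar alternation of extension and improvement is used for mean curvature flow in \cite{CM}. The growing modes are removed by modulating the centre and the scale.

\smallskip\noindent\textit{Step 4 (Instability).} We adapt the alternative between neutral and stable modes from \cite{FK,MeZ}. For $\flat_*<0$ it shows that a type I solution converges exponentially at an ODE point. A volume count shows that exponential convergence is exceptional. Degenerate singularities of other equations are perturbed away by related arguments in \cite{HV,FRS,SX,Sz}.

\paragraph{Organization of the paper.} Sections \ref{sec:resc}--\ref{sec:inst} carry out these four steps in order. Section \ref{sec:inst} does not use Theorem \ref{thm:pl}.

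\paragraph{Notations.} We write
\[
A=1+i\beta,\qquad D=1+i\delta,\qquad \Pi q=D\re q .
\]
All linear spaces are real. The map $\Pi$ is the projection of $\mathbb C$ onto $\R D$ along $i\R$. For matrices, $|Q|$ is the operator norm. We set $\langle y\rangle=(1+|y|^2)^{1/2}$ and
\[
\|f\|_N=\sup_{x}e^{-N|x|}|f(x)|,\qquad\|f\|=\|f\|_1\le\|f\|_{1/2}.
\]
The space $X$ consists of the continuous $f:\R^d\to\mathbb C$ with $\|f\|<\infty$. We often use that \eqref{cgl} is invariant under translations and constant phase shifts, and that $\lambda^a\psi(\lambda x,\lambda^2t)$ solves \eqref{cgl} with $\lambda^2\gamma$ in place of $\gamma$.

\section{Discrete rescaling formulation}\label{sec:resc}

In this section $\beta$ and $\delta$ are arbitrary, and constants may depend on them.

\subsection{The rescaled equation}

Write $\psi=U(t)v$, where $U(t)=\kappa(1-t)^{-D/(p-1)}$. Then
\begin{equation}\label{veq}
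v_t=A\Delta v+\frac{F(v)}{1-t}-\gamma v,\qquad F(v)=\frac D{p-1}\big(|v|^{p-1}-1\big)v .
\end{equation}
Fix $M\ge2$. From now on $F$ is multiplied by a smooth, radial, compactly supported cutoff with values in $[0,1]$, equal to $1$ for $|v|\le2M$. This does not affect solutions bounded by $2M$. The new $F$ is bounded, Lipschitz, smooth near $1$, and commutes with phase shifts. Its derivative at $1$ is $\Pi$, so
\begin{equation}\label{Flip}
|F(z)-F(z')-\Pi(z-z')|\le C\big(|z-1|+|z'-1|\big)|z-z'|\qquad(z,z'\in\mathbb C).
\end{equation}
In the variables $y=x/\sqrt{1-t}$, $s=-\log(1-t)$, and for $\gamma=0$, equation \eqref{veq} becomes
\begin{equation}\label{weq}
w_s=A\Delta w-\tfrac12y\cdot\nabla w+F(w).
\end{equation}
Its linearization at $w=1$ is $\cL=A\Delta-\frac12y\cdot\nabla+\Pi$.

The kernel of $e^{tA\Delta}$ has Gaussian decay. Hence, for $t$ in a bounded interval,
\begin{equation}\label{heat}
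\|e^{tA\Delta}f\|_N+\sqrt t\,\|\nabla e^{tA\Delta}f\|_N\le C_N\|f\|_N .
\end{equation}

\begin{lemma}[Local Gronwall estimate]\label{lem:gron}
Let $N\ge1$ and $2\le R\le\infty$. Suppose that on $B_R\times(0,t_1]$
\[
|f_t-A\Delta f|\le K_0|f|+\eps\,t^{-1/2}e^{N|x|},\qquad|f(x,0)|\le\eps e^{N|x|}.
\]
If $R<\infty$, assume $|f|\le\eps e^{NR}$ for $R-1\le|x|\le R$. If $R=\infty$, assume that $\|f(t)\|_N$ is bounded. Then $|f|\le C\eps e^{N|x|}$ on $B_R\times[0,t_1]$. The constant depends on $N$, $K_0$ and an upper bound for $t_1$, but not on $R$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff equal to $1$ on $B_{R-1}$ and supported in $B_R$, with $\chi=1$ if $R=\infty$. Then
\[
(\partial_t-A\Delta)(\chi f)=\chi(f_t-A\Delta f)-2A\operatorname{div}(f\nabla\chi)+Af\Delta\chi .
\]
Duhamel's formula and \eqref{heat} give $\|\chi f(t)\|_N\le C\eps+C\int_0^t\|\chi f\|_N$. Now apply Gronwall's inequality. Where $\chi\neq1$ the bound holds by assumption.
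\end{proof}

\subsection{The linearized flow}

Let $\mathcal P_j$ denote the real polynomials of degree at most $j$, and set
\[
E_0=D\mathcal P_0,\qquad E_1=D\mathcal P_1,\qquad E_2=D\mathcal P_2\oplus i\R .
\]
For a real symmetric matrix $Q$ let
\[
P_Q(y)=D\big(y^TQy-2(1-\beta\delta)\tr Q\big).
\]
Then $E_2=E_1\oplus\{P_Q\}\oplus i\R$. Since $AD=(1-\beta\delta)D+i\beta(1+\delta^2)$, we have
\begin{equation}\label{modes}
\cL D=D,\qquad\cL(Dy_k)=\tfrac12Dy_k,\qquad\cL i=0,\qquad\cL P_Q=2i\beta(1+\delta^2)\tr Q .
\end{equation}

\begin{lemma}\label{lem:lin}
The spaces $E_j$ are invariant under $e^{S\cL}$. There is $C_1$ such that for all $S\ge3$, $f\in X$, $h\in E_j$ and $j=0,1,2$,
\begin{gather*}
\|e^{S\cL}f\|_{1/2}\le C_1e^S\|f\|,\qquad
\inf_{g\in E_j}\|e^{S\cL}f-g\|_{1/2}\le C_1Se^{(1-j)S/2}\|f\|,\\
\|e^{S\cL}h\|\ge(C_1S)^{-1}e^{(2-j)S/2}\|h\| .
\end{gather*}
\end{lemma}

\begin{proof}
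The invariance and the lower bound follow from \eqref{modes}. Let $\|f\|=1$, and let $u$ solve $u_t=A\Delta u+(1-t)^{-1}\Pi u$ with $u(0)=f$. Then $e^{S\cL}f(y)=u(e^{-S/2}y,1-e^{-S})$.

All spatial derivatives of $u$ solve the same equation. By \eqref{heat} and Gronwall's inequality there is $m$, independent of $k$, such that
\[
\|\nabla^ku(t)\|\le C_k(1-t)^{-m}\qquad(k\ge0,\ \tfrac12\le t<1).
\]
We may take $m\in\{\frac32,\frac52,\dots\}$. The ODE $u_t=(1-t)^{-1}\Pi u$ has the propagator $I-\Pi+\frac{1-t'}{1-t}\Pi$ from time $t'$ to time $t$. Treating $A\Delta u$ as a source, we get
\[
\|\nabla^ku(t)\|\le\frac{C_k}{1-t}\Big(1+\int_{1/2}^t(1-t')^{1-m}\,dt'\Big).
\]
This replaces $m$ by $\max(1,m-1)$ for all $k$ at once, so after finitely many steps $m=1$. Integrating $\partial_t(I-\Pi)u=(I-\Pi)A\Delta u$, we find at $t=1-e^{-S}$
\[
\|\nabla^ku\|\le C_ke^S,\qquad\|\nabla^k(I-\Pi)u\|\le C_kS .
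\]
The first estimate of the lemma follows. The Taylor polynomial of $\Pi u$ at $0$ of degree $j$ lies in $E_j$. At $x=e^{-S/2}y$ the remainder is at most $Ce^S|x|^{j+1}e^{|x|}\le Ce^{(1-j)S/2}e^{|y|/2}$. The part $(I-\Pi)u$ is at most $CSe^{|y|/2}$, which suffices for $j=0,1$. For $j=2$ we subtract its value at $0$, which lies in $i\R$, and gain a factor $e^{-S/2}$.
\end{proof}

We now fix $S$. Put
\[
L=e^{S\cL},\qquad t_*=1-e^{-S},\qquad\sigma=e^{-S/3},\qquad\eps_*=\frac1{4(d+3)},\qquad\mu_j=e^{(2-j-\eps_*)S/2}.
\]
By Lemma \ref{lem:lin} we can take $S$ so large that $\sigma\le\frac1{100}$ and
\begin{equation}\label{gap}
\|Lh\|\ge2\mu_j\|h\|\quad(h\in E_j),\qquad\inf_{g\in E_j}\|Lf-g\|_{1/2}\le\frac\sigma2\mu_j\|f\|\quad(f\in X).
\end{equation}
Note that $e^{S/2}\ge1000$, $\mu_1\ge2$ and $\mu_2\le1$. From here on, constants may depend on $S$ and $M$.

\subsection{The renormalization map and the law for $Q$}

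For $v\in X$ and $|\gamma|\le1$, solve the truncated equation \eqref{veq} on $\R^d$ with initial data $v$, and define
\[
(\cR_\gamma v)(y)=v(e^{-S/2}y,t_*).
\]
This map commutes with phase shifts. Lemma \ref{lem:gron} with $R=\infty$ and \eqref{heat} give, for $t\le t_*$,
\begin{equation}\label{basic}
\|v(t)-1\|+\sqrt t\,\|\nabla v(t)\|\le C(\|v-1\|+|\gamma|),\qquad\|v(t)-v'(t)\|\le C\|v-v'\| .
\end{equation}
The substitution $x=e^{-S/2}y$ turns a bound in $\|\cdot\|_N$, $N\le500$, into a bound in $\|\cdot\|_{1/2}$. Therefore \eqref{Flip}, \eqref{basic} and Lemma \ref{lem:gron} with $N=2$ imply
\begin{align}
\|\cR_\gamma v-\cR_\gamma v'-L(v-v')\|_{1/2}&\le C\big(\|v-1\|+\|v'-1\|+|\gamma|\big)\|v-v'\|,\label{R1}\\
\|\cR_\gamma v-\cR_0v\|_{1/2}&\le C|\gamma|\,\|v\| .\label{R2}
\end{align}

\begin{lemma}[Approximate profile]\label{lem:W}
There are polynomials $W_Q(y)$ of degree at most $4$, with $W_Q-1-P_Q$ homogeneous quadratic in $Q$, such that for small $Q$
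\[
\|\cR_0W_Q-e^{i\vt}W_{Q+4\flat_*SQ^2}\|_{1/2}\le C|Q|^3\quad\text{for some }\vt\in\R\text{ with }|\vt|\le C|Q| .
\]
\end{lemma}

\begin{proof}
If $w=e^\varphi$ has modulus near $1$, then \eqref{weq} reads
\begin{equation}\label{logeq}
\varphi_s=\cL\varphi+A\nabla\varphi\cdot\nabla\varphi+\tfrac{p-1}2D(\re\varphi)^2+O(|\re\varphi|^3).
\end{equation}
We look for a polynomial $V_Q$ and a real number $\nu(Q)$, both quadratic in $Q$, such that
\begin{equation}\label{second}
\cL V_Q+4AD^2y^TQ^2y+\tfrac{p-1}2D(\re P_Q)^2=4\flat_*P_{Q^2}+i\nu(Q).
\end{equation}
Let $g=y^TQy$. Then $\cL(Dg^2)=-Dg^2+AD(4g\tr Q+8y^TQ^2y)$. With the first guess $V_Q=\frac{p-1}2Dg^2$, the left side of \eqref{second} is a constant plus the quadratic form
\[
k=2(p-1)\big(AD-(1-\beta\delta)D\big)g\tr Q+4\big((p-1)AD+AD^2\big)y^TQ^2y .
\]
Its real part is
\[
\re k=4\big[(p-1)(1-\beta\delta)+1-\delta^2-2\beta\delta\big]y^TQ^2y=4\flat_*\,y^TQ^2y .
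\]
Write $k=D\re k+ik'$ with $k'$ a real quadratic form. Since $\cL(ik')=-ik'+\text{const}$, adding $ik'$ to $V_Q$ removes the term $ik'$. Adding a real multiple of $D$ then corrects the constant modulo $i\R$. This proves \eqref{second}.

Define $W_Q=1+P_Q+V_Q+\frac12P_Q^2$, which is the Taylor polynomial of $\exp(P_Q+V_Q)$ of order two in $Q$. Let $Q(s)$ solve \eqref{law} with $Q(0)=Q$, and let $\vt_s=2\beta(1+\delta^2)\tr Q(s)+\nu(Q(s))$ with $\vt(0)=0$. Insert $e^{i\vt(s)}W_{Q(s)}$ into \eqref{weq}, factor out the phase, and replace $F(1+q)$ by its quadratic Taylor polynomial. The residual is a polynomial in $(y,Q(s))$. By \eqref{modes}, \eqref{logeq} and \eqref{second}, it has no terms of order less than three in $Q(s)$. The replacement costs at most $C|q|^3$ for all $q\in\mathbb C$.

So the true residual is $O(|Q|^3\langle y\rangle^{12})$ for $0\le s\le S$. We return to the variables $(x,t)$, apply Lemma \ref{lem:gron}, and use $Q(S)=Q+4\flat_*SQ^2+O(|Q|^3)$.
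\end{proof}

\begin{lemma}[One step]\label{lem:step}
Let $h\in E_1$, $e\in X$ and $|\gamma|\le1$, and suppose that $\omega=|Q|+\|h\|+\|e\|$ is small. Then
\[
\cR_\gamma(W_Q+h+e)=e^{i\vt}(W_{Q'}+h'+e'),
\]
where $h'\in E_1$, $|\vt|\le C\omega$, and
\begin{align}
\|h'-Lh\|+|Q'-Q-4\flat_*SQ^2|&\le C_2\|e\|,\label{step1}\\
\|e'\|_{1/2}&\le\tfrac\sigma2\|e\|+C\big(|Q|^3+\omega\|h\|+\omega\|e\|+|\gamma|\big).\label{step2}
\end{align}
\end{lemma}

\begin{proof}
Put $Q_1=Q+4\flat_*SQ^2$. By \eqref{R2}, \eqref{R1} and Lemma \ref{lem:W}, the image equals $e^{i\vt_1}(W_{Q_1}+Lh+Le)$ with $|\vt_1|\le C|Q|$, up to an error bounded by the last term of \eqref{step2}. By \eqref{gap} we can write $Le=i\vt_2+P_{Q_2}+h_2+e_2$ with $h_2\in E_1$ and
\[
\|e_2\|_{1/2}\le\tfrac\sigma2\|e\|,\qquad|\vt_2|+|Q_2|+\|h_2\|\le C\|e\| .
\]
Take $\vt=\vt_1+\vt_2$, $Q'=Q_1+Q_2$ and $h'=Lh+h_2$. The new errors are $O(\omega\|e\|)$.
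\end{proof}

\section{Pseudolocality}\label{sec:pl}

For an open set $\Omega$ we use the scale invariant Morrey norm
\[
[f]_\Omega=\sup\Big\{\frac{\ell^a}{|B_\ell|}\int_{B_\ell(x)}|f|\ :\ B_{4\ell}(x)\subset\Omega\Big\}.
\]
In Sections \ref{sec:en}--\ref{sec:mor} \emph{all constants are independent of $\delta$}.

\subsection{A local energy inequality}\label{sec:en}

Let $\zeta=(1-|x|)_+$, and set
\[
Y(t)=\int|\psi|^2\zeta^{d+2},\qquad m(t)=\int_{B_1}|\psi| .
\]

\begin{lemma}\label{lem:en}
There are $K_*,c,C>0$, depending only on $d,p,\beta$, with the following property. Let $\psi$ be a solution in $B_2$ with $|\gamma|\le1$. At each positive time at which $[\psi(t)]_{B_2}\le K_*$, we have $m\le C$ and
\begin{equation}\label{energy}
Y'+cY+c\int\big(|\nabla\psi|^2+|\psi|^{p+1}\big)\zeta^{d+2}\le Cm^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bound on $m$ follows by covering $B_1$ with balls of radius $\frac14$ centred in $B_1$. Multiply \eqref{cgl} by $\overline\psi\zeta^{d+2}$ and take the real part. The term containing $\delta$ drops out, and Young's inequality gives
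\begin{equation}\label{en1}
Y'+\int|\nabla\psi|^2\zeta^{d+2}\le2\int|\psi|^{p+1}\zeta^{d+2}+C\int|\psi|^2\zeta^d .
\end{equation}
Take a Whitney cover of $B_1$ by balls $B^j=B_{r_j}(x_j)$ with $r_j=\zeta(x_j)/8$, such that the doubled balls $2B^j$ have bounded overlap. On $2B^j$ the function $\zeta$ is comparable to $r_j$.

For the nonlinear term we use Hedberg's argument \cite{H}. Let $\mathcal M_j$ be the maximal function of $|\nabla\psi|\mathbf 1_{2B^j}$. For $x\in B^j$ and $\ell\le r_j$, comparing $\psi(x)$ with its mean over $B_\ell(x)$ gives
\[
|\psi(x)|\le K_*\ell^{-a}+C\ell\,\mathcal M_j(x).
\]
If $|\psi(x)|\ge2K_*r_j^{-a}$, we choose $\ell$ with $K_*\ell^{-a}=\frac12|\psi(x)|$ and get $|\psi|^{p+1}\le CK_*^{p-1}\mathcal M_j^2$ at $x$. Otherwise $|\psi|^{p+1}\le CK_*^{p-1}r_j^{-2}|\psi|^2$ at $x$. Integrate over $B^j$, use the $L^2$ maximal inequality, multiply by $r_j^{d+2}$ and sum over $j$. This gives
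\begin{equation}\label{en2}
\int|\psi|^{p+1}\zeta^{d+2}\le CK_*^{p-1}\int\big(|\nabla\psi|^2\zeta^{d+2}+|\psi|^2\zeta^d\big).
\end{equation}
Next, the compact embedding of $H^1$ in $L^2$ on a ball gives, for every $\eps>0$,
\[
r_j^{d}\int_{B^j}|\psi|^2\le\eps\,r_j^{d+2}\int_{B^j}|\nabla\psi|^2+C_\eps\Big(\int_{B^j}|\psi|\Big)^2 .
\]
Summing over $j$, we obtain
\begin{equation}\label{en3}
Y\le\int|\psi|^2\zeta^d\le C\eps\int|\nabla\psi|^2\zeta^{d+2}+C_\eps m^2 .
\end{equation}
For $K_*$ and $\eps$ small, \eqref{en1}--\eqref{en3} imply \eqref{energy}.
\end{proof}

\subsection{The phase gradient mechanism}

The next lemma is the only place where the size of $\delta$ is used. It follows the phase difference between two nearby points. This quantity plays the role of the mixed term in hypocoercive estimates \cite{V}.

\begin{lemma}\label{lem:flat}
Let $\psi_n$ solve \eqref{cgl} on an open set $\Omega\times I$, with parameters $|\delta_n|\to\infty$ and $|\gamma_n|\le1$. If $\psi_n$ and $\nabla\psi_n$ are bounded in $L^2_{\rm loc}(\Omega\times I)$, then $\nabla|\psi_n|\to0$ in the sense of distributions.
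\end{lemma}

\begin{proof}
Fix real functions $\chi\in C_c^\infty(0,\infty)$ and $\varphi\in C_c^\infty(\Omega\times I)$. Define $J,J_1\in C_c^\infty(\mathbb C^2)$ by
\begin{align*}
J(z,z')&=\chi(|z|)\chi(|z'|)\im(z\overline{z'}),\\
J_1(z,z')&=\big(|z|^{p-1}-|z'|^{p-1}\big)\chi(|z|)\chi(|z'|)\re(z\overline{z'}).
\end{align*}
We drop the index $n$ and put $\psi'(x,t)=\psi(x+h,t)$ for small $h\in\R^d$. By the chain rule,
\[
\partial_tJ(\psi,\psi')=\delta J_1(\psi,\psi')+dJ\big[A\Delta\psi,\,A\Delta\psi'\big]+dJ\big[(|\psi|^{p-1}-\gamma)\psi,\,(|\psi'|^{p-1}-\gamma)\psi'\big].
\]
Test this identity with $\varphi$. The left side and the last term give bounded contributions, because $J$ has compact support. After one integration by parts, the term with the Laplacians is controlled by the local $L^2$ norm of $\nabla\psi$. Hence, uniformly in $n$ and $h$,
\begin{equation}\label{twopoint}
\Big|\iint\varphi\,J_1(\psi,\psi')\Big|\le\frac C{|\delta|}.
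\end{equation}

Let $G(r)=(p-1)\int_0^r\varrho^p\chi(\varrho)^2\,d\varrho$. The function $J_1(z,z')-G(|z|)+G(|z'|)$ has bounded second derivatives, and it vanishes together with its gradient on the diagonal $z=z'$. It is therefore $O(|z-z'|^2)$. Since $\iint|\varphi||\psi-\psi'|^2\le C|h|^2$, estimate \eqref{twopoint} gives
\[
\Big|\iint\big(\varphi(x,t)-\varphi(x-h,t)\big)G(|\psi|)\Big|\le C\big(|\delta|^{-1}+|h|^2\big).
\]
The function $G$ is bounded. Taking $|h|=|\delta|^{-1/2}$ and dividing by $|h|$, we get
\[
\Big|\iint G(|\psi_n|)\nabla\varphi\Big|\le C|\delta_n|^{-1/2}.
\]
Given $\eps\in(0,1)$, choose $\chi$ so that $0\le G'\le1$ and $G'=1$ on $[\eps,1/\eps]$. Then $0\le r-G(r)\le\eps(1+r^2)$. Hence $\limsup_n|\iint|\psi_n|\nabla\varphi|\le C\eps$, where $C$ is independent of $\eps$.
\end{proof}

\subsection{Propagation of the Morrey bound}\label{sec:mor}

\begin{proposition}\label{prop:mor}
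There are $\delta_0,\eta_*>0$, depending only on $d,p,\beta$, with the following property. Let $|\delta|\ge\delta_0$, $|\gamma|\le1$ and $t_1\le\eta_*$. If $\psi$ is a solution on $B_1\times[0,t_1]$ with $|\psi(\cdot,0)|\le\eta_*$, then $[\psi(t)]_{B_1}<K_*$ for $0\le t\le t_1$.
\end{proposition}

\begin{proof}
Suppose not. The map $t\mapsto[\psi(t)]_{B_1}$ is continuous, because $\psi$ is uniformly continuous. So there are solutions $\psi_n$, with $|\delta_n|\to\infty$ and $\sup|\psi_n(\cdot,0)|\to0$, whose Morrey norms first reach $K_*$ at times $t_n\to0$. Choose balls $B_{2\ell_n}(x_n)\subset B_1$ such that $B_{\ell_n/2}(x_n)$ realizes at least half of $[\psi_n(t_n)]_{B_1}$. Set
\[
u_n(x,t)=\ell_n^a\psi_n(x_n+\ell_nx,\,t_n+\ell_n^2t),\qquad\tau_n=t_n/\ell_n^2 .
\]
Then $u_n$ is a solution on $\Omega_n\times[-\tau_n,0]$, where $\Omega_n\supset B_2$ is a ball of radius $1/\ell_n$. We have $[u_n(t)]_{\Omega_n}\le K_*$, and $u_n(\cdot,-\tau_n)\to0$ uniformly.

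Let $Y_n,m_n$ be the quantities of Lemma \ref{lem:en} for $u_n$. The choice of the balls and \eqref{energy} give
\begin{equation}\label{contra}
0<c'\le Y_n(0)\le o(1)+C\int_{-\tau_n}^0e^{ct}m_n(t)^2\,dt,\qquad m_n\le C .
\end{equation}
Pass to a subsequence with $\tau_n\to\tau\in[0,\infty]$. By \eqref{contra} we have $\tau>0$, and hence $\ell_n\to0$. After passing to a further subsequence, there is an open set $\Omega\supset B_2$, either a half-space or $\R^d$, each compact subset of which lies in $\Omega_n$ for large $n$.

Apply Lemma \ref{lem:en}, rescaled to small balls in $\Omega$, starting from the time $-\tau_n$. It shows that $u_n$ and $\nabla u_n$ are bounded in $L^2_{\rm loc}(\Omega\times(-\tau,0))$. Along a subsequence, $|u_n|$ converges weakly in this space to some $\rho\ge0$. By Lemma \ref{lem:flat}, $\rho$ depends only on $t$.

The Morrey bound passes to the limit. It gives $\rho(t)\le K_*\ell^{-a}$ for almost every $t$, whenever $\Omega$ contains a closed ball of radius $4\ell$. Since $\ell$ can be arbitrarily large, $\rho=0$. Thus $m_n\to0$ in $L^1_{\rm loc}(-\tau,0)$, which contradicts \eqref{contra}.
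\end{proof}

\subsection{Proof of Theorem \ref{thm:pl}}

Fix $|\delta|\ge\delta_0$. Constants may now depend on $\delta$. By scaling we take $r=1$. Let $\eta_0\le\eta_*$ be small. By Proposition \ref{prop:mor}, Lemma \ref{lem:en} applies at all times to
\[
u(z,t)=\ell^a\psi(x+\ell z,\ell^2t),\qquad x\in B_{1/2},\quad\ell\le\tfrac14 .
\]
Put
\[
\mathfrak m(x,\ell)=\sup_{0\le t\le t_1}\ell^{a-d}\int_{B_\ell(x)}|\psi(t)| .
\]
For $\ell=\frac14$, inequality \eqref{energy} gives $Y\le Y(0)+Ct_1\le C\eta_0$. Hence $\mathfrak m(x,\frac18)\le C\eta_0^{1/2}$. We carry this smallness to all scales by an iteration of the kind used in \cite{CKN}.

\medskip\noindent\textbf{Smallness at all scales.}
Let $\bar m=\mathfrak m(x,\ell)+\eta_0$. Fix a time $t$ in the interval of definition of $u$, and let $t_0=\max(0,t-1)$. By \eqref{energy}, $Y\le C\bar m^2$ at all times, and so $\int_{t_0}^t\int_{B_{1/2}}|u|^{p+1}\le C\bar m^2$.

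Let $\chi$ be a cutoff equal to $1$ on $B_{1/4}$ and supported in $B_{1/2}$. Duhamel's formula from the time $t_0$ gives $\chi u(t)=u_1+u_2$, where
\[
u_2=\int_{t_0}^te^{(t-t')(A\Delta-\ell^2\gamma)}\big(\chi D|u|^{p-1}u\big)\,dt' .
\]
The function $u_1$ is the sum of the free evolution of $\chi u(t_0)$ and the terms with derivatives of $\chi$. The free evolution is $O(\bar m)$, because either $t-t_0=1$, or $t_0=0$ and $|u(t_0)|\le\eta_0$. The other terms are $O(\bar m)$ on $B_{1/8}$, because the kernel and its gradient are bounded away from the diagonal. With H\"older's inequality for $u_2$, we get
\begin{equation}\label{split}
\sup_{B_{1/8}}|u_1|\le C\bar m,\qquad\|u_2\|_{L^1}\le C\bar m^{\frac{2p}{p+1}} .
\end{equation}
Therefore, for $\theta\le\frac18$,
\[
\mathfrak m(x,\theta\ell)\le C\theta^a\bar m+C\theta^{a-d}\bar m^{\frac{2p}{p+1}} .
\]
Fix $\theta$ with $C\theta^a\le\frac14$. Since $\frac{2p}{p+1}>1$, we have $\mathfrak m(x,\theta\ell)\le\frac12(\mathfrak m(x,\ell)+\eta_0)$ whenever $\bar m$ is small. Iterating from $\ell=\frac18$ gives
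\begin{equation}\label{allscales}
\mathfrak m(x,\ell)\le C\eta_0^{1/2}\qquad(x\in B_{1/2},\ \ell\le\tfrac18).
\end{equation}

\medskip\noindent\textbf{The pointwise bound.}
Let $(x,t')$ maximize $(\frac12-|x|)^a|\psi|$ on $\overline{B_{1/2}}\times[0,t_1]$, and suppose that the maximum exceeds $8^a$. Take $\ell=|\psi(x,t')|^{-1/a}\le\frac18(\frac12-|x|)$. Then $|u|\le2^a$ on $B_1$ at all times, and $|u(0,t'/\ell^2)|=1$. Now $|u|^p\le C|u|$, so we can bound $u_2$ pointwise. With \eqref{split} this gives
\[
1\le C\bar m+C\int_0^1\min(1,\bar m\,t^{-d/2})\,dt .
\]
By \eqref{allscales} this is impossible for small $\eta_0$. So the maximum is at most $8^a$, and $|\psi|\le32^a$ on $B_{1/4}\times[0,t_1]$.\qed

\medskip
We will use Theorem \ref{thm:pl} through the following consequence.

\begin{lemma}[Local continuous dependence]\label{lem:dep}
Let $|\delta|\ge\delta_0$. For all $M_0,t_1,\eps>0$ there are $\varrho,\eps'>0$ such that the following holds for all $|\gamma|\le M_0$ and $R>0$. Let $\psi_1$ be a solution on $\R^d\times[0,t_1]$ with $|\psi_1|\le M_0$. Let $\psi$ be a solution on $B_{R+\varrho}\times[0,t_1]$ with $|\psi-\psi_1|\le\eps'$ at $t=0$. Then $|\psi-\psi_1|\le\eps$ on $B_R\times[0,t_1]$.
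\end{lemma}

\begin{proof}
We may assume $\eps'\le\eps\le1$. Choose $r\le1$ with $M_0+1\le\eta_0r^{-a}$ and $M_0r^2\le1$. Suppose that $|\psi-\psi_1|\le\eps$ on $B_{R'}\times[0,t']$, as is the case for $R'=R+\varrho$ and $t'=0$. Let $t''=\min(t'+\eta_0r^2,t_1)$.

By Theorem \ref{thm:pl}, $|\psi|\le C$ on $B_{R'-1}\times[0,t'']$. Apply Lemma \ref{lem:gron}, with $N=1$, to $\psi-\psi_1$ on all balls of radius $\varrho_1$ in $B_{R'-1}$. This gives
\[
|\psi-\psi_1|\le C(\eps'+e^{-\varrho_1})\le\eps\quad\text{on }B_{R'-1-\varrho_1}\times[0,t''],
\]
if $\eps'$ is small and $\varrho_1$ is large. After $\lceil t_1/(\eta_0r^2)\rceil$ steps we reach $t_1$, having lost a bounded amount of radius.
\end{proof}

\section{Stability analysis and finite time blowup}\label{sec:blow}

In this section $|\delta|\ge\delta_0$, so $\flat_*<0$. The truncation level is $M=2$.

\subsection{Stability of a shallow dip}

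\begin{proposition}\label{prop:trap}
Let $H$ be a positive definite matrix and let $\Gamma\ge0$. There is $\eta>0$ with the following property. Let $0<b\le\eta$, $|\gamma|\le\eta$ and $\Omega=B_{\log(1/b)}$. Let $\Theta(x)=k\cdot x+x^TGx$ be a real polynomial with $|k|^2+|G|\le\Gamma b$. If
\begin{equation}\label{data}
\big|\kappa^{-1}e^{-i\Theta}\psi_0-1-bD\,x^THx\big|\le\eta b\,e^{|x|}\quad\text{in }\Omega,
\end{equation}
then there is no solution on $\Omega\times[0,2]$ with initial data $\psi_0$.
\end{proposition}

\begin{proof}
Suppose that $\psi$ is such a solution. Choose $\Gamma_1$ so that $4|\flat_*|$ and the eigenvalues of $H^{-1}$ lie in $[2/\Gamma_1,\Gamma_1/2]$. Constants may depend on $H$, $\Gamma$ and $\Gamma_1$. We first fix a small $\eta_1$ and then take $\eta$ much smaller. The symbol $o(\cdot)$ refers to $\eta\to0$ with $\eta_1$ fixed, uniformly in $n$. Set
\[
s_n=b^{-1}+nS,\qquad R_n=\tfrac12\log s_n,\qquad\cE_n=\eta_12^{-n}b+s_n^{-5/2}.
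\]
For small $\eta$ we have $s_n\cE_n\le2\eta_1$ and $\cE_{n+1}\ge\frac12\cE_n$.

\medskip\noindent\textbf{The induction hypothesis.}
We construct modulation parameters $(x_n,t_n,\lambda_n,\vt_n,Q_n)$. They define $v_n$ and $\Theta_n$ by
\[
\psi(x_n+\lambda_nx,\,t_n+\lambda_n^2t)=\lambda_n^{-a}e^{i\vt_n}U(t)v_n(x,t),\qquad\Theta_n(x)=\Theta(x_n+\lambda_nx)-\Theta(x_n).
\]
Where $|v_n|\le4$, the function $v_n$ solves \eqref{veq} with $\gamma_n=\lambda_n^2\gamma$. We require
\begin{gather}
|e^{-i\Theta_n}v_n(\cdot,0)-W_{Q_n}|\le\cE_ne^{|x|}\quad\text{in }B_{R_n},\label{H1}\\
\Gamma_1^{-1}s_nI\le Q_n^{-1}\le\Gamma_1s_nI .\label{H2}
\end{gather}
We also require $x_0=0$, $t_0=0$, $\lambda_0\le\frac{11}{10}$ and, for $j<n$,
\begin{equation}\label{H3}
\lambda_{j+1}\le\lambda_j/10,\qquad|x_{j+1}-x_j|\le\lambda_j/10,\qquad t_{j+1}=t_j+\lambda_j^2t_* .
\end{equation}
These conditions give $|x_n|\le1$, $\lambda_nR_n\le\frac{11}{10}R_0$ and $t_n+\lambda_n^2<2$. So $v_n$ is defined on $B_{R_n}\times[0,t_*]$.

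If the construction succeeds for all $n$, then $|\psi(x_n,t_n)|\ge\frac\kappa2\lambda_n^{-a}\to\infty$. This contradicts the continuity of $\psi$ and proves the proposition.

For $n=0$, note that $bDx^THx=P_{bH}+cD$ with $c=2(1-\beta\delta)b\tr H$. Take $Q_0=bH$, $\lambda_0=e^{-c/a}$ and $\vt_0=\delta c$, so that $v_0(x,0)=\kappa^{-1}e^{-cD}\psi_0(\lambda_0x)$. By \eqref{data}, the left side of \eqref{H1} is at most $C\eta be^{|x|}\le\cE_0e^{|x|}$.

Now assume that the parameters have been constructed up to the index $n$. Put $\nu_n=\lambda_n\sqrt\eta$, and note that
\begin{equation}\label{negl}
\nu_nb+s_n^{-3}=o(\cE_n).
\end{equation}

\medskip\noindent\textbf{(a) A bound during one step.}
On $B_{R_n}$ we have $|e^{-i\Theta_n}v_n(\cdot,0)-1|\le Cs_n^{-1/2}$ and $|\nabla\Theta_n|\le C\nu_n$. So on every ball of fixed radius in $B_{R_n}$, the function $v_n(\cdot,0)$ is within $o(1)$ of a constant of modulus one. Apply Lemma \ref{lem:dep} to $Uv_n$ on these balls. For $\psi_1$ take the spatially constant solution of initial modulus $\kappa$ with the matching phase. It satisfies $|\psi_1|\le\frac32|U|$ on $[0,t_*]$, since $\gamma_n$ is small. We obtain
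\begin{equation}\label{apriori}
|v_n|\le2\quad\text{on }B_{R_n/2}\times[0,t_*].
\end{equation}

\medskip\noindent\textbf{(b) Comparison with a solution on $\R^d$.}
Let $e=\chi\,(e^{-i\Theta_n}v_n(\cdot,0)-W_{Q_n})$, where $0\le\chi\le1$ equals $1$ on $B_{R_n/2}$ and is supported in $B_{R_n}$. Then $\|e\|\le\cE_n$. Let $\tilde v$ solve the truncated equation \eqref{veq} with $\gamma=0$ and data $W_{Q_n}+e$. By \eqref{basic},
\[
\|\tilde v-1\|+\sqrt t\,\|\nabla\tilde v\|\le Cb .
\]
To account for $\gamma_n$ and $\Theta_n$, let $Z(x,t)=e^{i\Theta_n(x)}z(t)$, where
\[
z'=\frac{F(z)}{1-t}-\gamma_nz+A\big(i\Delta\Theta_n-|\nabla\Theta_n(0)|^2\big)z,\qquad z(0)=1 .
\]
Then $|z-1|\le C\nu_n^2$ on $[0,t_*]$. The residual of $Z\tilde v$ in \eqref{veq}, with parameter $\gamma_n$, is
\[
AZ\Big[\big(|\nabla\Theta_n|^2-|\nabla\Theta_n(0)|^2\big)\tilde v-2i\nabla\Theta_n\cdot\nabla\tilde v\Big]+\frac{e^{i\Theta_n}}{1-t}\Big[F(z)\tilde v+zF(\tilde v)-F(z\tilde v)\Big].
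\]
The second bracket vanishes when $z=1$ and when $\tilde v=1$. Since $F$ is bounded, Lipschitz and smooth near $1$, this bracket is $O(|z-1||\tilde v-1|)$. For the first bracket we use $|\nabla\Theta_n(0)|\le C\lambda_n\sqrt b$ and $|\nabla^2\Theta_n|\le C\lambda_n^2b$. Altogether, the residual is at most $C\nu_nb\,t^{-1/2}e^{2|x|}$.

Apply Lemma \ref{lem:gron} to $f=v_n-Z\tilde v$, with $R=R_n/2=\frac14\log s_n$ and $N=13$. We have $f(\cdot,0)=0$ in $B_R$. By \eqref{apriori}, $|f|\le Ce^R=Cs_n^{-3}e^{13R}$ in $B_R\times[0,t_*]$. With \eqref{negl} this gives
\[
|f|\le o(\cE_n)\,e^{13|x|}\quad\text{on }B_R\times[0,t_*].
\]
Next apply Lemma \ref{lem:step} to $\tilde v$, with $h=0$ and $\gamma=0$. For $|y|\le e^{S/2}R$ we obtain
\begin{equation}\label{after}
v_n(e^{-S/2}y,t_*)=e^{i\vt}Z(e^{-S/2}y,t_*)\big(W_{Q'}+h'+e''\big)(y),\qquad|e''(y)|\le\sigma\cE_ne^{|y|/2},
\end{equation}
where $h'=D(c_0+\xi_0\cdot y)$ and
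\begin{equation}\label{Qn}
|c_0|+|\xi_0|+\big|Q'-Q_n+4|\flat_*|SQ_n^2\big|\le C\cE_n .
\end{equation}

\medskip\noindent\textbf{(c) The matrix $Q$.}
Set $Q_{n+1}=Q'$. By \eqref{H2}, \eqref{Qn} and $s_n\cE_n\le2\eta_1$, this matrix is invertible, and
\begin{equation}\label{Qinv}
Q_{n+1}^{-1}=Q_n^{-1}+4|\flat_*|S\,I+O\big(s_n^2\cE_n+s_n^{-1}\big).
\end{equation}
Summing this relation over all the steps so far gives
\[
Q_{n+1}^{-1}=s_0H^{-1}+4|\flat_*|(n+1)S\,I+O\big((\eta_1+\sqrt\eta)\,s_{n+1}\big).
\]
By the choice of $\Gamma_1$, this proves \eqref{H2} for $n+1$. The sign $\flat_*<0$ is used here.

\medskip\noindent\textbf{(d) Modulation of the centre and the scale.}
Let $\xi=-\frac12(Q')^{-1}\xi_0$, so that $|\xi|\le Cs_n\cE_n\le1$. Translation by $\xi$ cancels the linear part of $h'$:
\[
(P_{Q'}+h')(\xi+y)=P_{Q'}(y)+cD,\qquad c=c_0+\tfrac12\xi_0\cdot\xi=O(\cE_n).
\]
It changes $W_{Q'}-P_{Q'}$ by $O(s_n^{-2}|\xi|\langle y\rangle^3)$. Define $\mu>0$ by $\mu^a|z(t_*)|e^c=1$. Then $|\mu-1|\le C(\cE_n+\nu_n^2)$, and dilation by $\mu$ changes $W_{Q'}$ by $O(s_n^{-1}|\mu-1|\langle y\rangle^4)$. Using \eqref{negl}, we get
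\begin{equation}\label{remod}
(W_{Q'}+h')(\xi+\mu y)=e^{cD}W_{Q'}(y)+o(\cE_n)\langle y\rangle^4 .
\end{equation}
Set
\[
t_{n+1}=t_n+\lambda_n^2t_*,\qquad x_{n+1}=x_n+\lambda_ne^{-S/2}\xi,\qquad\lambda_{n+1}=\mu e^{-S/2}\lambda_n .
\]
Then \eqref{H3} holds for $j=n$. Up to a constant phase, $v_{n+1}(y,0)$ equals $\mu^av_n(e^{-S/2}(\xi+\mu y),t_*)$. Also, $\Theta_n(e^{-S/2}(\xi+\mu y))-\Theta_{n+1}(y)$ is constant. We choose $\vt_{n+1}$ to absorb all constant phases.

For $|y|\le R_{n+1}$ we have $|\xi+\mu y|\le1+2|y|\le e^{S/2}R$. Hence \eqref{after} and \eqref{remod} give
\[
|e^{-i\Theta_{n+1}}v_{n+1}(y,0)-W_{Q_{n+1}}(y)|\le\big(2\sigma+o(1)\big)\cE_ne^{|y|}\le\cE_{n+1}e^{|y|}.
\]
This is \eqref{H1} for $n+1$, and the induction is complete.
\end{proof}

\subsection{Proof of Theorem \ref{thm:min}}

We may assume $x_0=0$ and $\phi(0)>0$. Near $0$ write $\phi=\phi(0)e^{Dg+i\theta}$, with real $C^2$ functions $g=\log|\phi/\phi(0)|$ and $\theta$ vanishing at $0$. By \eqref{locmin}, $g=x^THx+o(|x|^2)$ with $H$ positive definite. Let $\Theta_*$ be the Taylor polynomial of $\theta$ of degree two. Then
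\[
\phi(x)=\phi(0)e^{i\Theta_*(x)}\big(1+Dx^THx+o(|x|^2)\big).
\]
Let $\lambda=T_\Lambda^{1/2}$, so that $\lambda^a\Lambda\phi(0)=\kappa$. We apply Proposition \ref{prop:trap} to $\lambda^a\psi(\lambda x,\lambda^2t)$, with $b=\lambda^2$ and $\Theta(x)=\Theta_*(\lambda x)$. The quantities $H$, $\Gamma$ and $\eta$ do not depend on $\Lambda$.

For large $\Lambda$ we have $b\le\eta$, $\lambda^2|\gamma|\le\eta$ and $\lambda\log(1/b)<r$. The Taylor remainder contributes $o(b)|x|^2$ to the left side of \eqref{data}. The difference $\psi_0-\Lambda\phi$ contributes at most $\eps_0\Lambda^{1-p}/\phi(0)=C_\phi\eps_0b$. So \eqref{data} holds if $\eps_0$ is small and $\Lambda$ is large.\qed

\subsection{Proof of Theorem \ref{thm:gen}}

We need a standard consequence of backward uniqueness \cite{BT}. It holds for all $\beta,\delta,\gamma$.

\begin{lemma}\label{lem:dense}
Let $\psi$ be a bounded solution of \eqref{cgl} in $\R^d\times(0,t_1]$. The flow from time $0$ to time $t_1$ of the equation linearized at $\psi$ maps $C_0(\R^d)$ onto a dense subspace of $C_0(\R^d)$.
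\end{lemma}

\begin{proof}
Suppose that a finite measure annihilates the range. Solve the adjoint equation with this measure as terminal value, and reverse time. We obtain $u$ with $|u_t-\overline A\Delta u|\le C|u|$ and $u(t_1)=0$, such that $u(t)$ converges weakly to the measure as $t\downarrow0$. By parabolic smoothing, $u\in C((0,t_1];H^1)\cap L^2_{\rm loc}((0,t_1];H^2)$.

Where $u(t)\ne0$, put $q=\|\nabla u\|_{L^2}^2/\|u\|_{L^2}^2$. Since $(\Delta+q)u$ is orthogonal to $u$ in complex $L^2$,
\[
\tfrac12q'\|u\|_{L^2}^2=-\re\langle u_t,(\Delta+q)u\rangle\le-\|(\Delta+q)u\|_{L^2}^2+C\|u\|_{L^2}\|(\Delta+q)u\|_{L^2}\le C\|u\|_{L^2}^2 .
\]
So $q$ stays bounded forward in time. As $\frac d{dt}\log\|u\|_{L^2}\ge-q-C$, a nonzero solution cannot reach zero. Thus $u\equiv0$, and the measure vanishes.
\end{proof}

Let $\eta$ be given by Proposition \ref{prop:trap} for $H=I$ and $\Gamma=0$. Fix $\eps>0$, and let $c(t)$ be the spatially constant solution with $c(0)=\eps$. It blows up because $\gamma\le0$. So there is $t_1>0$ such that $|c(t_1)|=\kappa\lambda^{-a}$ with $\lambda^2|\gamma|\le\eta$.

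The polynomial $D|x|^2$ is a limit in $X$ of compactly supported functions. By Lemma \ref{lem:dense}, there is $\varphi\in C_0(\R^d)$ whose image $\varphi_1$ under the flow linearized at $c$ satisfies
\[
\big\|\varphi_1(\lambda\,\cdot)/c(t_1)-D|x|^2\big\|\le\eta/4 .
\]
The flow of \eqref{cgl} is $C^1$ in $L^\infty$. Hence for small $b>0$ we have $b\le\eta$ and $b\|\varphi\|_{L^\infty}\le\eps$, the solution $\psi_1$ with data $\eps+b\varphi$ is bounded on $[0,t_1]$, and
\[
\big\|\psi_1(\lambda\,\cdot,t_1)/c(t_1)-1-bD|x|^2\big\|\le\eta b/2 .
\]
Fix such a $b$. By Lemma \ref{lem:dep}, there are a ball $B$ and $\eps'>0$ with the following property. If $|\psi_0-\eps-b\varphi|\le\eps'$ on $B$ and the solution exists up to time $t_1$, then $\lambda^a\psi(\lambda\,\cdot,t_1)$ satisfies \eqref{data} after a phase shift. By Proposition \ref{prop:trap}, every such $\psi_0$ blows up by time $t_1+2\lambda^2$.

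Let $0\le\chi\le1$ be a compactly supported cutoff equal to $1$ on $B$. To any continuous compactly supported function, add a distant translate of $\chi(\eps+b\varphi)$. This changes it by at most $2\eps$, and the result is an interior point of the set of blowup data. Since $\eps$ is arbitrary, the interior of that set is dense in $C_0(\R^d)$.\qed

\section{Refined asymptotics and instability of ODE type blowup}\label{sec:inst}

In this section we assume only that $\flat_*<0$. For a solution on $\R^d\times[0,T)$ and a point $x_*$, put
\begin{equation}\label{wdef}
w(y,s)=\kappa^{-1}(T-t)^{\frac D{p-1}}\psi(x_*+y\sqrt{T-t},t),\qquad s=-\log(T-t).
\end{equation}
If $|w|\le2M$ on $[s,s+S]$ and $s$ is large, then $w(s+S)=\cR_{\gamma e^{-s}}w(s)$.

\subsection{Exponential convergence at ODE points}

\begin{proposition}\label{prop:exp}
Let $\flat_*<0$. If $\psi$ has type I blowup and $x_*$ is an ODE point, then there are $\vt_*\in\R$ and $C$ such that $\|w(s)-e^{i\vt_*}\|\le Ce^{-s/4}$ for all $s>-\log T$.
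\end{proposition}

\begin{proof}
Choose $M\ge2$ with $|w|\le M$.

\medskip\noindent\textbf{(a) Decomposition.}
By parabolic regularity and \eqref{odepoint}, the translates of $w$ in $s$ subconverge locally, as $s\to\infty$, to solutions of \eqref{weq} of the form $e^{i\theta}$. For such a solution, the real part of \eqref{logeq} gives $\beta\Delta\theta+|\nabla\theta|^2=0$. If $\beta\ne0$, then $e^{\theta/\beta}$ is positive and harmonic. So in all cases $\theta$ is independent of $y$. Since $w$ is bounded, it follows that $\min_\vt\|w(s)-e^{i\vt}\|\to0$.

Fix a large $s_0$. Let $w_n=w(s_0+nS)$, $\gamma_n=\gamma e^{-s_0-nS}$ and $\eps_n=\min_\vt\|w_n-e^{i\vt}\|$. Start from $Q_0=0$, $h_0=0$ and $\|e_0\|=\eps_0$. Lemma \ref{lem:step} then defines recursively
\[
w_n=e^{i\vt_n}(W_{Q_n}+h_n+e_n),\qquad\omega_n=|Q_n|+\|h_n\|+\|e_n\| .
\]
The sum $E_1\oplus\{P_Q\}\oplus i\R$ is direct, so $\omega_n\le C(\eps_n+\|e_n\|)$ as long as $\omega_n$ is small. In that case Lemma \ref{lem:step} gives
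\[
\omega_{n+1}\le C(\omega_n+|\gamma_n|),\qquad\|e_{n+1}\|\le\tfrac12\|e_n\|+C(\eps_n^2+|\gamma_n|).
\]
By induction, the recursion continues for all $n$ if $s_0$ is large, and $\omega_n\to0$.

Put $m_n=\|e_n\|+|\gamma_n|^{1/2}$. As $n\to\infty$, Lemma \ref{lem:step} and \eqref{gap} give
\begin{equation}\label{sys}
\begin{gathered}
m_{n+1}\le\tfrac\sigma2m_n+o\big(m_n+\|h_n\|+|Q_n|^2\big),\qquad\|h_{n+1}\|\ge4\|h_n\|-C_2m_n,\\
|Q_{n+1}-Q_n-4\flat_*SQ_n^2|\le C_2m_n .
\end{gathered}
\end{equation}

\medskip\noindent\textbf{(b) The alternative.}
The quantity $k_n=m_n+|Q_n|^2$ satisfies $k_{n+1}\le2k_n+o(\|h_n\|)$. If $\|h_n\|>C_2k_n$ for some large $n$, then $\|h_{n+1}\|\ge3\|h_n\|>C_2k_{n+1}$. This would persist and contradict $h_n\to0$. So for all large $n$,
\begin{equation}\label{mrec}
\|h_n\|\le C_2k_n,\qquad m_{n+1}\le\tfrac{2\sigma}3m_n+o(|Q_n|^2).
\end{equation}

Suppose first that $|Q_n|\le10C_2m_n$ for all large $n$. Then $m_{n+1}\le\sigma m_n$ eventually, so $\omega_n+|\vt_{n+1}-\vt_n|\le Ce^{-nS/3}$. This gives the proposition at the times $s_0+nS$, and \eqref{basic} gives it in between.

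Otherwise $|Q_n|>10C_2m_n$ for arbitrarily large $n$. For such $n$, \eqref{sys} gives $|Q_{n+1}|\ge\frac45|Q_n|$, and \eqref{mrec} gives $|Q_{n+1}|>10C_2m_{n+1}$. So the inequality holds for all large $n$, and
\[
\frac{m_{n+1}}{|Q_{n+1}|^2}\le2\sigma\frac{m_n}{|Q_n|^2}+o(1).
\]
Hence $Q_n\ne0$ and $m_n=o(|Q_n|^2)$. Consequently
\begin{equation}\label{neutral}
\|e^{-i\vt_n}w_n-1-P_{Q_n}\|\le C|Q_n|^2,\qquad Q_{n+1}=Q_n-4|\flat_*|SQ_n^2+o(|Q_n|^2).
\end{equation}
We show that this is incompatible with the type I bound.

\medskip\noindent\textbf{(c) Exclusion of the neutral case.}
If $-|Q_n|$ were an eigenvalue of $Q_n$ for all large $n$, then by \eqref{neutral} the smallest eigenvalue would be negative and decreasing. This contradicts $Q_n\to0$. So for infinitely many $n$ there is a unit vector $\xi$ with $\xi^TQ_n\xi=|Q_n|$.

Fix a large $K$, and then take such an $n$ large. Put
\[
u_0=e^{-i\vt_n}w_n(\cdot+K\xi),\qquad u_{j+1}=\cR_{\gamma_{n+j}}u_j,\qquad c=K^2|Q_n| .
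\]
The $u_j$ are rescalings of $\psi$ about another point, so $|u_j|\le M$. By \eqref{neutral},
\[
\|u_0-1-cD\|+|\gamma_n|\le Cc/K .
\]
Here and below, constants are independent of $K$ and $n$.

Let $z(s)$ solve $z_s=F(z)$ with $z(0)=1+cD$, and let $z_j=z(jS)$, so that $z_{j+1}=\cR_0z_j$. The function $g=1-|z|^{1-p}$ starts at a value comparable to $c$. It satisfies $0\le g_s\le g$, and $g_s=g$ while $|z|\le2M$. So there is a first $j_*$ with $|z_{j_*}|\ge2M$, and $ce^{j_*S}\le C$. Since $|F(z)|\le Cg$, we also have $|z_j-1|\le Cce^{jS}$.

By \eqref{R1} and \eqref{R2}, the differences $f_j=u_j-z_j$ satisfy
\[
\|f_{j+1}-Lf_j\|\le C\big(ce^{jS}+\|f_j\|\big)\|f_j\|+C|\gamma_n| .
\]
Lemma \ref{lem:lin} gives $\|L^j\|\le C_1e^{jS}$. Hence the numbers $\alpha_j=\|f_j\|/(ce^{jS})$ obey
\[
\alpha_j\le\frac CK+C\sum_{l<j}ce^{lS}(1+\alpha_l)\alpha_l .
\]
Since $\sum_{l<j_*}ce^{lS}\le C$, the discrete Gronwall inequality gives $\alpha_j\le C/K$ for $j\le j_*$, provided that $K$ is large. Then $|u_{j_*}(0)|\ge2M-C/K>M$, a contradiction.
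\end{proof}

\begin{remark}[The nature of the singularity]\label{rem:II}
Let $\psi$ be a solution on $\R^d$ with bounded data as in Proposition \ref{prop:trap} and blowup time $T$. The induction in that proof runs as long as $t_{n+1}<T$. It may stop, because the solution may blow up outside the dip first. We do not know whether this happens.

If it never stops, the blowup is of type II. Indeed, for large $n$ the parameters in step (d) satisfy $\xi=O(s_n^{-3/2})$ and $\mu=1+O(s_n^{-5/2})$. So $x_n$ converges to a point $x_*$, with $|x_n-x_*|=o(\lambda_n)$ and $T-t_n=\lambda_n^2(1+O(s_n^{-5/2}))$. By step (b) and \eqref{basic}, $x_*$ is an ODE point. By \eqref{H1} and \eqref{Qinv}, along the times $t_n$,
\[
|w(y,s)|=1+\frac{|y|^2-2d(1-\beta\delta)}{4|\flat_*|\,s}+o\Big(\frac1s\Big).
\]
Proposition \ref{prop:exp} rules this out for type I blowup.
\end{remark}

\subsection{Proof of Theorem \ref{thm:meagre}}

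The proof is the same in $C_0$ and in $L^\infty$. Call $\mathbf z=(x_*,T,\vt)\in\R^d\times(0,\infty)\times\R$ a \emph{frame}, and write $w_{\mathbf z}=e^{-i\vt}w$ with $w$ as in \eqref{wdef}. Let $M\ge2$ be an integer and $\cK$ a compact set of frames. Let $\cF(M,\cK)$ be the set of data for which there is $\mathbf z\in\cK$ such that the solution exists on $[0,T)$ and
\begin{equation}\label{flatset}
|w_{\mathbf z}|\le M,\qquad\|w_{\mathbf z}(s)-1\|\le Me^{-s/4}\qquad(s>-\log T).
\end{equation}
This set is closed, by continuous dependence on the data. We show that for each $M$, every frame $\mathbf z_0$ has a compact neighbourhood $\cK$ such that $\cF(M,\cK)$ has empty interior. Countably many of these neighbourhoods cover all frames, so the theorem then follows from Proposition \ref{prop:exp}.

\medskip\noindent\textbf{Invariant cones.}
By \eqref{gap} and the invariance of $E_j$, we have $\dist(Lf,E_j)\le\frac\sigma2\mu_j\dist(f,E_j)$ in $X$. Choose $\alpha>0$ small and then $\alpha'>0$ much smaller. For $j=0,1,2$, \eqref{gap} then gives
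\begin{equation}\label{cone}
\left.\begin{aligned}\dist(f,E_j)&\le\alpha\|f\|\\ \|f'-Lf\|&\le\alpha'\|f\|\end{aligned}\right\}
\quad\Longrightarrow\quad\|f'\|\ge\mu_j\|f\|,\quad\dist(f',E_j)\le\alpha\|f'\| .
\end{equation}

\medskip\noindent\textbf{A family of perturbations.}
Let $T_0$ be the time component of $\mathbf z_0$. Fix $s_0$ so large that $t_0=T_0-e^{-s_0}>0$ and $Me^{-s_0/4}+|\gamma|e^{-s_0}$ is much smaller than $\alpha'$. For $\mathbf z$ near $\mathbf z_0$, let $\mathcal T_{\mathbf z}$ be the linear map that sends $\psi(\cdot,t_0)$ to $w_{\mathbf z}(\cdot,-\log(T-t_0))$. Put
\[
h_0=D,\qquad h_k=Dy_k\quad(1\le k\le d),\qquad h_{d+1}=P_I,\qquad h_{d+2}=i .
\]
Let $\alpha''>0$ be much smaller than $\alpha$. Choose $\Phi_k\in C_c(\R^d)$ with $\|\mathcal T_{\mathbf z_0}\Phi_k-h_k\|<\alpha''$. Take $\cK$ so small that these inequalities, and also $|\log(T-t_0)+s_0|\le1$, hold for all $\mathbf z\in\cK$.

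Suppose that $\psi_0$ is an interior point of $\cF(M,\cK)$. By Lemma \ref{lem:dense}, there are $\varphi_k\in C_0(\R^d)$ whose linearized evolutions at time $t_0$ are as close to $\Phi_k$ as we wish. Let $\psi^\ell$ be the solution with data $\psi_0+\sum_k\ell_k\varphi_k$. The flow is $C^1$, so there is a closed cube $\mathcal C\subset\R^{d+3}$ about $0$ on which these data lie in $\cF(M,\cK)$ and
\begin{equation}\label{f0}
\Big\|\mathcal T_{\mathbf z}\big(\psi^{\ell'}(t_0)-\psi^\ell(t_0)\big)-\sum_k(\ell_k'-\ell_k)h_k\Big\|\le2\alpha''\sum_k|\ell_k'-\ell_k|\qquad(\ell,\ell'\in\mathcal C,\ \mathbf z\in\cK).
\end{equation}

\medskip\noindent\textbf{Nearby frames force nearby parameters.}
Let $n$ be large and $\rho=e^{-nS/2}$. From now on constants may depend on everything except $n$. Suppose that $\psi^\ell$ and $\psi^{\ell'}$ satisfy \eqref{flatset} in frames $\mathbf z,\mathbf z'\in\cK$ with
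\begin{equation}\label{cell}
|T-T'|\le\rho^{5/2},\qquad|x_*-x_*'|\le\rho^{3/2},\qquad|\vt-\vt'|\le\rho^{1/2}.
\end{equation}
Let $s_1=-\log(T-t_0)$, and view $\psi^{\ell'}$ in the frame $\mathbf z$ for $s_1\le s\le s_1+nS$. On this interval $r=\frac{T-t}{T'-t}=1+O(\rho^{1/2})$, and
\[
w^{\ell'}_{\mathbf z}(y,s)=e^{i(\vt'-\vt)}r^{\frac D{p-1}}\,w^{\ell'}_{\mathbf z'}\big(\sqrt r\,y+O(\rho^{1/2}),\,s+\log r\big).
\]
Use the second bound in \eqref{flatset} for $|y|\le\rho^{-1/4}$, and the first for larger $y$. For large $n$ this gives
\[
|w^{\ell'}_{\mathbf z}|\le2M,\qquad\|w^{\ell'}_{\mathbf z}(s)-1\|\le2Me^{-s/4}+C\rho^{1/2}.
\]
Let $f_k=(w^{\ell'}_{\mathbf z}-w^\ell_{\mathbf z})(s_1+kS)$. Then $\|f_n\|\le C\rho^{1/2}$. By \eqref{R1} and the choice of $s_0$, we also have $\|f_{k+1}-Lf_k\|\le\alpha'\|f_k\|$ for $k<n$.

Suppose that $\sum_k(\ell'_k-\ell_k)h_k\in E_j$. Then \eqref{f0} gives $\dist(f_0,E_j)\le\alpha\|f_0\|$ and $\|f_0\|\ge c|\ell-\ell'|$. Applying \eqref{cone} $n$ times, we obtain
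\begin{equation}\label{sep}
|\ell-\ell'|\le C\mu_j^{-n}\rho^{1/2}=C\rho^{\frac52-j-\eps_*}.
\end{equation}

\medskip\noindent\textbf{The volume count.}
Cover $\cK$ by at most $C\rho^{-\frac52-\frac{3d}2-\frac12}$ compact cells contained in $\cK$, such that any two frames in a cell satisfy \eqref{cell}. For a given cell, let $\mathcal A$ be the closed set of $\ell\in\mathcal C$ for which \eqref{flatset} holds with a frame in that cell. Write $\R^{d+3}=\R\times\R^d\times\R^2$, and apply \eqref{sep} with $j=2,1,0$ in turn:
\begin{itemize}
\item the projection of $\mathcal A$ to $\R^2$ has diameter at most $C\rho^{\frac12-\eps_*}$;
\item when the last two coordinates are fixed, the slice has diameter at most $C\rho^{\frac32-\eps_*}$;
\item when all coordinates but the first are fixed, the slice has diameter at most $C\rho^{\frac52-\eps_*}$.
\end{itemize}
By Fubini's theorem, $|\mathcal A|\le C\rho^{\frac52+\frac{3d}2+1-(d+3)\eps_*}$. The sets $\mathcal A$ cover $\mathcal C$, so
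\[
|\mathcal C|\le C\rho^{\frac12-(d+3)\eps_*}=C\rho^{1/4}.
\]
Letting $n\to\infty$ gives a contradiction. Hence $\cF(M,\cK)$ has empty interior, and Theorem \ref{thm:meagre} is proved.\qed

\end{document}
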